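\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[textwidth=14cm,hcentering]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=\roman*)}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\Y}{\mathcal Y}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{exem}[theo]{Example}

\title[Rational fibrations of $\M_g$, essential dimension]{Rational fibrations of moduli spaces of curves, essential dimension of arbitrary \'etale covers}
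\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every non-trivial finite \'etale cover of the moduli stack of complex curves of genus $g\geqslant 3$ has essential dimension $3g-3$. More generally, the fundamental group of a general fibre of any rational map from this stack to a variety of smaller dimension surjects onto the mapping class group. We also compute the essential dimension of a large class of covers of moduli spaces of marked curves.

\medskip
\noindent\textsc{R\'esum\'e.} Nous montrons que tout rev\^etement \'etale fini non trivial du champ des courbes complexes de genre $g\geqslant 3$ est de dimension essentielle $3g-3$. Plus g\'en\'eralement, le groupe fondamental d'une fibre g\'en\'erale de toute application rationnelle de ce champ vers une vari\'et\'e de dimension inf\'erieure se surjecte sur le groupe modulaire. Nous traitons aussi une large classe de rev\^etements dans le cas marqu\'e.
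\end{abstract}

\maketitle

\section{Introduction}

The problem of Kronecker and Klein asks for the least number of variables on which an algebraic function can be made to depend by a rational substitution. We consider it for the unramified algebraic functions of the moduli of a curve. These are the finite \'etale covers $\Y\to\M_g$ of the moduli stack over $\CC$, or equivalently the actions
\[
\rho\colon \pi_1^{orb}(\M_g)=\Gamma_g\longrightarrow \mathfrak S_N
\]
of the mapping class group on finite sets. The number in question is the \emph{essential dimension} $\ed(\Y/\M_g)$ of J.~Buhler and Z.~Reichstein \cite{BR}. It is at most $3g-3$, and the cover is called \emph{incompressible} when equality holds.

\medskip

We solve this problem for \emph{all} covers and in every genus $g\geqslant 3$. We also obtain a statement on the \emph{discrete} fundamental group, which applies to every rational fibration of $\M_g$.

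The obstacle is that the finite quotients of $\Gamma_g$ are not classified, so that the monodromy of a cover at infinity cannot be computed. We overcome it by exhibiting one abelian inertia group at infinity in which every primitive element normally generates $\Gamma_g$.

\subsection{Inertia at infinity, essential dimension}

Consider first the cover $\M_g[\ell]\to\M_g$ given by the choice of a symplectic basis of the $\ell$-torsion of the Jacobian. B.~Farb, M.~Kisin and J.~Wolfson proved by arithmetic methods that it is incompressible \cite{FKW}. For a prime $p$ dividing $\ell$, it even remains so after any extension of degree prime to $p$. In other words, its \emph{essential $p$-dimension} $\ed_p$ equals $3g-3$.

P.~Brosnan and N.~Fakhruddin then recovered this result from the local monodromy at the boundary, in the line of the fixed point method of \cite{RY}. They extended it to certain covers that come from a topological quantum field theory \cite{BF}.

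\medskip

In these cases the monodromy is given by an explicit linear representation. There are many other covers. For instance, the moduli spaces of unramified $G$-covers of curves, with $G$ non-abelian simple, have alternating monodromy groups in large genus \cite{DT}. To our knowledge, whether $\M_g$ has any non-trivial compressible \'etale cover was not known for any $g\geqslant3$.

\begin{theoA}
Let $g\geqslant 3$, and let $\Y\to\M_g$ be a finite \'etale cover with non-trivial monodromy $\rho$. Then
\[
\ed(\Y/\M_g)=3g-3 .
\]
More precisely, $\ed_p(\Y/\M_g)=3g-3$ for some prime $p$ that divides the order of the image under $\rho$ of a non-separating Dehn twist.
\end{theoA}

The valuative form of the fixed point method reduces this statement to one on \emph{primitive multitwists}, that is, products of powers of disjoint Dehn twists whose exponents have greatest common divisor $1$ (see Section~\ref{sec:inertia}). To study them, we attach to any homomorphism defined on the mapping class group some \emph{commutation exponents}, which are read on four-holed spheres (see Section~\ref{sec:exponents}). We deduce in Section~\ref{sec:normal} that the primitive multitwists along the pants decomposition given by a simple polyhedron are all normal generators.

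\subsection{Rational fibrations and fundamental group}

By a theorem of A.~Gibney, S.~Keel and I.~Morrison, the space $\overline M_g$ of stable curves has no non-constant \emph{morphism} to a projective variety of smaller dimension \cite{GKM}. \emph{Rational} maps are plentiful, since each subfield of the function field gives one. The Lefschetz theorems control the fundamental group of their fibres only under a positivity assumption. For $\M_g$, no such assumption is needed.

\begin{theoB}
Let $g\geqslant 3$ and $n\geqslant 0$, and let $f\colon\M_{g,n}\dashrightarrow Z$ be a dominant rational map to a variety of dimension less than $3g-3$. Then the fundamental group of each irreducible component of a general fibre of $f$ surjects onto the mapping class group $\Gamma_{g,n}$.
\end{theoB}

Thus no non-trivial local system on $\M_g$, with finite or infinite monodromy, is generically a pull-back from a variety of smaller dimension. The proof combines the same normal generation theorem with a monomial change of coordinates at the boundary.

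As a complement, Section~\ref{sec:marked} gives criteria for a cover of a moduli space of $n$-marked curves to have essential dimension $3g-3+n$. They apply to the Hurwitz spaces of simply branched covers of curves of genus at least $3$.

\section{Covers of moduli spaces, inertia at infinity, primitive multitwists}\label{sec:inertia}

We recall the description of the inertia at a maximally degenerate curve. We then reduce the questions on essential dimension and on rational fibrations to a question on multitwists. Throughout the paper the base field is $\CC$ and $g\geqslant3$.

\subsection{Inertia lattices, Dehn twists}

Let $S$ be a closed oriented surface of genus $g$ with $n\geqslant0$ marked points, and put $d=3g-3+n$. We write $\Gamma_{g,n}$ for its pure mapping class group, and $\Gamma_{g,[n]}$ for the group in which the marked points may be permuted. These are the orbifold fundamental groups of the stacks $\M_{g,n}$ and $\M_{g,[n]}=[\M_{g,n}/\mathfrak S_n]$.

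In this section $(\M,\Gamma)$ stands for either pair. The curves without non-trivial automorphisms form a dense open subvariety $M^\circ\subset\M$, whose function field we denote by $K$. Since $\M$ is smooth, $\pi_1(U)\to\Gamma$ is surjective for every dense open $U\subset M^\circ$.

A curve on $S$ is a simple closed curve which avoids the marked points, and $T_c$ is the Dehn twist about $c$. A \emph{multicurve} is a non-empty set of disjoint, pairwise non-isotopic curves, none of which bounds a disc with at most one marked point. It is contained in a \emph{pants decomposition}, that is, a multicurve with $d$ components.

\begin{defi}
Let $C$ be a multicurve. For $a\in\ZZ^C$, we put $\tau_a=\prod_{c\in C}T_c^{a_c}$. We call $\tau_a$ a \emph{primitive multitwist along $C$} if the integers $a_c$ have greatest common divisor $1$. Some of them may be zero.
\end{defi}

Let $P$ be a pants decomposition. Pinching its components gives a stable curve. The universal deformation of this curve has as base a polydisc $\Delta^d$, with one coordinate $t_i$ for each node \cite{DM}. The smooth fibres define an \'etale map
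\begin{equation}\label{eq:chart}
j_P\colon(\Delta^*)^d\longrightarrow\M^{an},
\end{equation}
which induces, up to conjugation, the homomorphism $\ZZ^P\to\Gamma$, $a\mapsto\tau_a$, on fundamental groups (see \cite[Ch.~X, XI]{ACG}). As $j_P$ extends to a map from $\Delta^d$ to the stack of stable curves, rational functions pull back to meromorphic germs. We obtain embeddings
\begin{equation}\label{eq:field}
K\subset\operatorname{Frac}\CC\{t_1,\dots,t_d\}\subset E:=\CC((t_1))\cdots((t_d)).
\end{equation}

\subsection{Essential dimension, a valuative bound}

The generic fibre of a finite \'etale cover $\Y\to\M$ is the spectrum of an \'etale $K$-algebra $A$.

\begin{defi}
The essential dimension $\ed(\Y/\M)$ is the least transcendence degree over $\CC$ of a subfield $\CC\subset K_0\subset K$ such that $A\simeq A_0\otimes_{K_0}K$ for an \'etale $K_0$-algebra $A_0$. For a prime $p$, the number $\ed_p(\Y/\M)$ is the minimum of the same quantity for the $K'$-algebras $A\otimes_KK'$, where $K'/K$ is finite of degree prime to $p$.
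\end{defi}

We have $\ed_p\leqslant\ed\leqslant d$. The next bound is an instance of a known method (see \cite{RY,CS}, and \cite{BF} for moduli of curves). We include its proof.

\begin{prop}\label{prop:ed}
Let $\Y\to\M$ be a finite \'etale cover with monodromy $\rho$, and let $C$ be a multicurve. Suppose that $\ker\rho$ contains no primitive multitwist along $C$. Then there is a prime $p$, dividing the order of $\rho(T_c)$ for every $c\in C$, such that $\ed_p(\Y/\M)\geqslant|C|$.
\end{prop}

\begin{proof}
The kernel of $a\mapsto\rho(\tau_a)$ has finite index in $\ZZ^C$ and contains no primitive vector. Its first elementary divisor is therefore divisible by a prime $p$, and the kernel lies in $p\ZZ^C$. In particular, $p$ divides the order of each $\rho(T_c)$. Complete $C$ to a pants decomposition $P$, and let $H$ be the finite abelian group generated by the $\rho(T_c)$ for $c\in P$. Its Sylow $p$-subgroup needs at least $|C|$ generators.

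The pull-back of $\Y$ by \eqref{eq:chart} is a disjoint union of Kummer covers. Hence, through \eqref{eq:field}, the absolute Galois group $\Gal_E\simeq\widehat\ZZ^d$ acts on the geometric points of $A\otimes_KE$ with image $H$.

Let $K'/K$ have degree prime to $p$, and suppose that $A\otimes_KK'$ descends to $K_0\subset K'$. The algebra $K'\otimes_KE$ has a field factor $L$ of degree prime to $p$ over $E$. The image $H'$ of $\Gal_L$ in $H$ has index prime to $p$, so it needs at least $|C|$ generators.

The field $L$ is henselian for a valuation $v$ that is trivial on $\CC$, with residue field $\CC$ and value group isomorphic to $\ZZ^d$. So $\Gal_L$ equals its inertia subgroup, and its image in $\Gal_{K_0}$ lies in an inertia group $I$ of $v|_{K_0}$. In residue characteristic zero we have $I\simeq\widehat\ZZ^e$, where $e$ is the rank of the free abelian group $v(K_0^\times)$ \cite[\S5.3]{EP}. Since $A\otimes_KL$ descends to $K_0$, the group $H'$ is a quotient of a closed subgroup of $I$. Thus $e\geqslant|C|$. Elements with linearly independent valuations are algebraically independent over $\CC$, so $K_0$ has transcendence degree at least $|C|$.
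\end{proof}

\subsection{Rational fibrations, monomial charts}

The counterpart of Proposition~\ref{prop:ed} for the discrete group is the following.

\begin{prop}\label{prop:fib}
Let $U\subset M^\circ$ be a dense open subset, and let $f\colon U\to Z$ be a dominant morphism to an irreducible variety. There is a normal subgroup $N$ of $\Gamma$ with the following properties.
\begin{enumerate}
\item For $z$ in a dense open subset of $Z$, and for each irreducible component $F$ of $f^{-1}(z)$, the image of $\pi_1(F)$ in $\Gamma$ contains $N$.
\item For every multicurve $C$ with $|C|>\dim Z$, the group $N$ contains a primitive multitwist along $C$.
\end{enumerate}
\end{prop}

\begin{proof}
We may shrink $U$ and $Z$, since this replaces the components of a general fibre by dense open subsets. We may also replace $\CC(Z)$ by its algebraic closure in $K$, which makes the general fibre irreducible. By generic topological triviality \cite[Cor.~5.1]{Ver}, we can then assume that $Z$ is smooth and affine, and that $f$ is a topological fibre bundle with irreducible fibres $F$. The sequence $\pi_1(F)\to\pi_1(U)\to\pi_1(Z)$ is exact. Let $N$ be the image in $\Gamma$ of the kernel of $\pi_1(U)\to\pi_1(Z)$. It is normal and satisfies i).

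Choose a smooth projective compactification $\overline Z\subset\mathbb P^k$ of $Z$, whose boundary is a normal crossing divisor, and which lies in no hyperplane. Complete $C$ to a pants decomposition $P$. There is a non-zero germ $h\in\CC\{t_1,\dots,t_d\}$ such that, near the origin, $j_P$ maps the locus $h\neq0$ into $U$. We also have $f\circ j_P=[h_0:\dots:h_k]$ for non-zero holomorphic germs $h_i$. We apply to $h,h_0,\dots,h_k$ the next lemma, which is proved below.

\begin{lem}\label{lem:mono}
Let finitely many non-zero elements of $\CC\{t_1,\dots,t_d\}$ be given. There is a matrix $(w_{ji})\in\GL_d(\ZZ)$ with positive entries such that the substitution $\mu\colon t_i=\prod_js_j^{w_{ji}}$ turns each of them into a monomial times a unit, and these monomials are totally ordered by divisibility.
\end{lem}

Let $\Delta_\varepsilon^d$ be a small polydisc in the variables $s_j$. The map $\mu\colon(\Delta^*_\varepsilon)^d\to(\Delta^*)^d$ induces an isomorphism on fundamental groups. Since $h\circ\mu$ does not vanish on $(\Delta^*_\varepsilon)^d$, the map $j_P\circ\mu$ takes its values in $U$. After dividing the $h_i\circ\mu$ by the least of their monomials, one of them becomes a unit. So $f\circ j_P\circ\mu$ extends to a holomorphic map $\varphi\colon\Delta_\varepsilon^d\to\overline Z$.

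The point $\varphi(0)$ has a neighbourhood $V$ with $\pi_1(V\cap Z)\simeq\ZZ^e$ for some $e\leqslant\dim Z$. For $\varepsilon$ small, $\varphi$ maps $(\Delta_\varepsilon^*)^d$ into $V\cap Z$, and so induces a homomorphism
\[
\lambda\colon\ZZ^P\longrightarrow\ZZ^e .
\]
An element $a$ of $\ker\lambda$ gives a loop in $U$ that is contractible in $Z$, so $\tau_a\in N$. As $|C|>e$, the group $\ZZ^C\cap\ker\lambda$ is non-zero. It is saturated in $\ZZ^C$ because $\ZZ^e$ is torsion-free. Hence it contains a primitive vector.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mono}]
By Dickson's lemma, the support of each series has finitely many minimal elements for the product order on $\mathbb N^d$. Let $\mathcal E$ be the set of all these exponents. Choose a primitive vector $w_1\in\ZZ^d$, with positive entries, such that $m\mapsto w_1\cdot m$ is injective on $\mathcal E$. Complete it to a basis $w_1,\dots,w_d$ of $\ZZ^d$. After adding a large multiple of $w_1$ to the other vectors, all the $w_j$ have positive entries and define the same strict order on $\mathcal E$.

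The substitution sends $t^m$ to $\prod_js_j^{w_j\cdot m}$. The images of the monomials with exponent in $\mathcal E$ are thus totally ordered by divisibility. For one of the series, let $m_0$ be the least of its minimal exponents. Every other exponent $m$ in its support satisfies $w_j\cdot m>w_j\cdot m_0$ for all $j$. So the series becomes the image of $t^{m_0}$ times a unit.
\end{proof}

\section{Four-holed spheres, commutation exponents}\label{sec:exponents}

Let $\rho\colon\Gamma_{g,n}\to Q$ be a homomorphism to an arbitrary group. We define integers that divide the exponents of the multitwists in $\ker\rho$. We compare them by sliding arcs, and we describe $\rho$ when one of them equals $1$.

For a compact subsurface $X\subset S$, let $\Gamma(X)\subset\Gamma_{g,n}$ be the subgroup of classes supported on $X$. The \emph{holes} of $X$ are its boundary circles and its marked points. We use the change of coordinates principle and the following facts, of which the first four are in \cite[Ch.~3--6]{FM}.

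\begin{enumerate}[label=(F\arabic*)]
\item If $X$ is a sphere with four holes, and $c\subset X$ is a curve with two holes on each side, then $\Gamma(X)$ is generated by $T_c$, one other twist, and the central boundary twists.
\item The kernel of the surjection $\Gamma_{g,n}\to\Gamma_{g,n-1}$ that forgets a marked point $x$ is the point-pushing group $\Pi_x$. It is the fundamental group, based at $x$, of the complement of the other marked points, and conjugation gives the natural action of $\Gamma_{g,n}$ on it.
\item The group $\Gamma_g$ is generated by the twists about the Lickorish curves. These are a meridian $m_i$ and a longitude $l_i$ on each handle, and for $1\leqslant i<g$ a curve $z_i$ that bounds a pair of pants with $m_i$ and $m_{i+1}$. The curve $l_i$ meets each of $m_i$, $z_{i-1}$, $z_i$ once.
\item The group $\Gamma_{g,n}$ is finitely generated and perfect. The map $\Gamma_g\to\Sp_{2g}(\ZZ)$ is surjective. Its kernel is the Torelli group $\mathcal I_g$.
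\item The quotient of $\mathcal I_g$ by the subgroup generated by the twists about separating curves is abelian (D.~Johnson \cite{Joh}).
\end{enumerate}

\subsection{Exponents of a homomorphism}

\begin{defi}
Let $k\in\{0,1,2\}$. A \emph{pair of type $k$} is a pair $(X,c)$ as follows. The subsurface $X\subset S$ is an embedded sphere with four holes, exactly $k$ of which are marked points, and $S\setminus X$ is connected. The curve $c\subset X$ has two holes on each side, and it separates the two marked points in $X$ if $k=2$.

The \emph{commutation exponent} $\nu(X,c)$ is the non-negative generator of the group
\[
\{a\in\ZZ\ :\ \rho(T_c)^a\text{ centralizes }\rho(\Gamma(X))\}.
\]
\end{defi}

Two pairs with the same marked points lie in the same $\Gamma_{g,n}$-orbit. Indeed, there is an orientation-preserving homeomorphism between them that fixes these points. It extends to $S$, since the complements are connected and have the same genus, number of boundary circles and marked points. So the exponent depends only on the marked points of $X$, and we denote it by
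\[
\nu_0,\qquad\nu_1(x),\qquad\nu_2(x,y)
\]
according to the type. By (F1), $\nu(X,c)=1$ if and only if $\rho(\Gamma(X))$ is abelian.

\begin{lem}\label{lem:divides}
Let $C$ be a multicurve, and let $a\in\ZZ^C$ satisfy $\rho(\tau_a)=1$. Let $(X,c)$ be a pair with $c\in C$, such that no other curve of $C$ meets the interior of $X$. Then $\nu(X,c)$ divides $a_c$.
\end{lem}

\begin{proof}
We have $\rho(T_c)^{a_c}=\prod_{c'\neq c}\rho(T_{c'})^{-a_{c'}}$, and each $T_{c'}$ centralizes $\Gamma(X)$.
\end{proof}

\subsection{Sliding arcs, comparison of exponents}

Let $\Sigma\subset S$ be a compact connected subsurface, let $u$ be a boundary circle of $\Sigma$, and let $v$ be another hole. An \emph{arc} is an embedded arc in $\Sigma$ from $u$ to $v$, whose interior avoids the holes. For an arc $\gamma$, let $z_\gamma$ be the curve that bounds a regular neighbourhood of $u\cup\gamma\cup v$ in $\Sigma$.

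\begin{prop}\label{prop:slide}
Suppose that we are in one of the following cases.
\begin{enumerate}
\item $\Sigma$ is the connected complement of two disjoint open unmarked annuli, $u$ lies on the first annulus, $v$ lies on the second, and $\nu=\nu_0$.
\item $\Sigma$ is the connected complement of one open unmarked annulus, $u$ lies on this annulus, $v$ is a marked point $x$, and $\nu=\nu_1(x)$.
\end{enumerate}
Then $\rho(T_{z_\gamma})^\nu$ does not depend on $\gamma$. In particular, it centralizes $\rho(\Gamma(\Sigma))$.
\end{prop}

Call two arcs \emph{adjacent} if they are disjoint and their union does not disconnect $\Sigma$. When $v$ is a marked point, disjointness is understood away from $v$. The proposition rests on a connectivity statement, whose first step is the usual surgery of arcs \cite{Hat}.

\begin{lem}\label{lem:arcs}
If $\Sigma$ has positive genus, any two arcs are joined, up to isotopy, by a sequence of arcs in which consecutive terms are adjacent.
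\end{lem}

\begin{proof}
If $v$ is a marked point, we remove a small disc around it. So we assume that $v$ is a boundary circle. Let $\gamma$ and $\gamma'$ be transverse arcs with distinct endpoints.

Suppose that they meet in $r>0$ points, and let $q$ be the first of these along $\gamma'$, starting from $u$. Follow $\gamma'$ from $u$ to $q$, and then $\gamma$ from $q$ to $v$. Push this embedded arc off itself, towards the inside of its corner at $q$. The result is disjoint from $\gamma$, and it meets $\gamma'$ in at most $r-1$ points. By induction, we may assume that $\gamma$ and $\gamma'$ are disjoint.

The arc $\gamma$ joins distinct boundary circles, so cutting along it leaves a connected surface of the same genus. If $\gamma$ and $\gamma'$ are not adjacent, they therefore cut $\Sigma$ into two pieces $\Sigma_1$ and $\Sigma_2$, whose genera add up to that of $\Sigma$. Each piece has a boundary circle formed by $\gamma$, a segment of $v$, $\gamma'$ and a segment of $u$. One piece, say $\Sigma_1$, has positive genus. It contains an arc $\gamma''$ from $u$ to $v$ that does not disconnect it. The complement of $\gamma\cup\gamma''$ is obtained by gluing $\Sigma_1\setminus\gamma''$ to $\Sigma_2$ along $\gamma'$, so it is connected. Thus $\gamma''$ is adjacent to $\gamma$, and likewise to $\gamma'$.
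\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:slide}]
The genus of $\Sigma$ is $g-2$ or $g-1$, which is positive. By Lemma~\ref{lem:arcs}, it suffices to compare two adjacent arcs $\gamma$ and $\gamma'$.

A regular neighbourhood $X$ of $u\cup v\cup\gamma\cup\gamma'$ in $\Sigma$ is a sphere whose holes are $u$, $v$ and two further circles. The set $\Sigma\setminus X$ is connected by adjacency. Each removed annulus is attached to it along its other boundary circle, so $S\setminus X$ is connected. Hence $(X,z_\gamma)$ is a pair of type $0$ in case i) and of type $1$ in case ii), with exponent $\nu$.

Both $z_\gamma$ and $z_{\gamma'}$ separate $u$ and $v$ from the other two holes of $X$. So $z_{\gamma'}=\phi(z_\gamma)$ for some $\phi\in\Gamma(X)$, and
\[
\rho(T_{z_{\gamma'}})^\nu=\rho(\phi)\,\rho(T_{z_\gamma})^\nu\,\rho(\phi)^{-1}=\rho(T_{z_\gamma})^\nu .
\]
The last assertion follows, since $\Gamma(\Sigma)$ permutes the isotopy classes of the $z_\gamma$.
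\end{proof}

\begin{cor}\label{cor:chain}
For every marked point $x$, the integer $\nu_1(x)$ divides $\nu_0$. For every other marked point $y$, the integer $\nu_2(x,y)$ divides $\nu_1(x)$.
\end{cor}

\begin{proof}
In a pair $(X,c)$ of type $1$, the curve $c$ bounds a pair of pants with two boundary circles $u$ and $v$ of $X$. Remove from $S$ open collars of $u$ and $v$ lying outside $X$. The remaining surface $\Sigma$ contains $X$, and it is connected through the third boundary circle of $X$. As $c=z_\gamma$ for an arc $\gamma$ in the pair of pants, case i) shows that $\rho(T_c)^{\nu_0}$ centralizes $\rho(\Gamma(X))$.

In a pair $(X,c)$ of type $2$, the curve $c$ and a boundary circle $u$ of $X$ bound an annulus whose only marked point is $x$. We remove an outer collar of $u$ and apply case ii) in the same way.
\end{proof}

\subsection{The case of exponent one}

We use the following observation. The fundamental group of a connected oriented surface of finite type and positive genus is generated by non-separating simple loops, for a base point in the interior or on the boundary. Indeed, the standard generators of the handles are such loops. Each peripheral generator is the quotient of two such loops, which pass on either side of the corresponding hole.

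\begin{prop}\label{prop:one}\mbox{}
\begin{enumerate}
\item If $n=0$ and $\nu_0=1$, then $\rho(\mathcal I_g)$ is nilpotent of class at most $2$.
\item If $\nu_1(x)=1$, then $\rho(\Pi_x)$ is nilpotent of class at most $2$.
\item If $\nu_2(x,y)=1$, and $\delta$ bounds a disc whose marked points are $x$ and $y$, then $\rho(T_\delta)$ is central in $\rho(\Gamma_{g,n})$.
\end{enumerate}
\end{prop}

\begin{proof}
i) For $1\leqslant h<g$, let $\delta_h$ be the standard curve that separates the first $h$ handles from the others. The only Lickorish curve that it meets is $z_h$. Let $\Sigma$ be obtained by cutting $S$ along $m_h$ and $m_{h+1}$. It is connected, it contains $\delta_h$, and $z_h$ is of the form $z_\gamma$. By Proposition~\ref{prop:slide}~i), $\rho(T_{z_h})$ commutes with $\rho(T_{\delta_h})$. So $\rho(T_{\delta_h})$ is central in $\rho(\Gamma_g)$ by (F3). Every non-trivial twist about a separating curve is conjugate to some $T_{\delta_h}$, and we conclude by (F5).

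\smallskip
ii) Choose a separating simple loop at $x$ that cuts off a one-holed torus containing no other marked point. Let $A=\langle\alpha,\beta\rangle$ be the fundamental group of this torus, with its standard generators, and let $B$ be that of the other side. They generate $\Pi_x$, and the separating loop $[\alpha,\beta]$ lies in $A\cap B$.

Let $\gamma\in B$ be a non-separating simple loop. A regular neighbourhood $X$ of $\alpha\cup\gamma$ is a pair of pants containing $x$. Its complement is connected: the two sides stay connected when cut along $\alpha$ and $\gamma$, and they remain glued along the rest of the separating loop. So $X$ belongs to a pair of type $1$, and $\rho(\Gamma(X))$ is abelian. The pushes along $\alpha$ and $\gamma$ lie in $\Gamma(X)$, so their images commute. The same holds for $\beta$ and $\gamma$. By the observation above, $\rho(A)$ and $\rho(B)$ centralize each other.

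It follows that $\rho([\alpha,\beta])$ is central in $R=\rho(\Pi_x)$, and then that $\rho(\alpha)$ lies in the second centre $Z_2(R)$. This subgroup is characteristic in $R$, hence normal in $\rho(\Gamma_{g,n})$. Every non-separating simple loop is conjugate to $\alpha^{\pm1}$ under $\Gamma_{g,n}$, and these loops generate $\Pi_x$. Thus $R=Z_2(R)$.

\smallskip
iii) Let $D$ be the disc, and let $\eta\subset D$ be an arc from $x$ to $y$. Every class in $\Gamma_{g,n-1}$ has a representative that is the identity on $D$. By (F2), $\Gamma_{g,n}$ is therefore generated by $\Pi_x$ and by classes that commute with $T_\delta$.

The observation, applied to the surface cut along $\eta$, shows that $\Pi_x$ is generated by the non-separating simple loops $\alpha$ that meet $\eta$ only at $x$. A regular neighbourhood $X$ of $\alpha\cup\eta$ is a non-separating annulus containing $x$ and $y$. It belongs to a pair of type $2$, so $\rho(\Gamma(X))$ is abelian. Both $T_\delta$ and the push along $\alpha$ lie in $\Gamma(X)$, so their images commute.
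\end{proof}

\begin{rem}
The commutators of twists about two curves that meet twice in a four-holed sphere are known as simply intersecting pair maps. The subgroup that they generate was studied by L.~Childers \cite{Chi}. The hypothesis $\nu_0=1$ concerns only those whose support has connected complement.
\end{rem}

\section{Polyhedral multicurves, normal generators}\label{sec:normal}

We construct a multicurve with $3g-3$ components, each of which belongs to a pair of type $0$. A single commutation exponent then divides all the coefficients of a relation among its twists. This leads to the group-theoretic result on which Theorems A and B depend.

\subsection{The multicurve of a simple polyhedron}\label{sec:poly}

Let $G\subset\RR^3$ be the $1$-skeleton of a tetrahedron if $g=3$, and of a prism over a $(g-1)$-gon if $g\geqslant4$. It is a trivalent graph with $3g-3$ edges, without loops or multiple edges. We use two further properties:
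\begin{enumerate}[label=(G\arabic*)]
\item $G$ stays connected after deleting one edge, one vertex, or two adjacent vertices;
\item two distinct faces of the polyhedron have at most one common edge.
\end{enumerate}

Identify $S$ with the boundary of a regular neighbourhood of $G$. Each edge $e$ gives a tube, with a meridian $c_e$. Fix an edge $e_0$, and choose on its tube consecutive meridians $c^0=c_{e_0},c^1,\dots,c^n$. Place the $i$-th marked point between $c^{i-1}$ and $c^i$. We put
\[
C_G=\{c_e\}_e,\qquad P_G=C_G\cup\{c^1,\dots,c^n\}.
\]
Then $P_G$ is a pants decomposition. Its pieces are a pair of pants for each vertex of $G$, and $n$ annuli with one marked point each.

\begin{lem}\label{lem:poly}\mbox{}
\begin{enumerate}
\item For $c\in P_G$, let $X_c$ be the union of the two pieces adjacent to $c$. Then $(X_c,c)$ is a pair of type $0$, $1$ or $2$.
\item Each $c\in C_G$ belongs to a pair $(X,c)$ of type $0$ such that no other curve of $C_G$ meets the interior of $X$.
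\end{enumerate}
\end{lem}

\begin{proof}
The subsurface $X_c$ is embedded, as $G$ has no loop or multiple edge. Its complement contains the pairs of pants of the remaining vertices, which are connected to each other by (G1). Every remaining marked annulus is joined to one of them along the tube of $e_0$. This proves i).

For ii) we take $X=X_c$, unless $c=c^0$ and $n\geqslant1$. In that case, the components of $S\setminus C_G$ adjacent to $c$ are an unmarked pair of pants $Y$, and a pair of pants $Y'$ containing all the marked points. Let $X$ be obtained from the closure of $Y\cup Y'$ by removing a collar of a boundary circle of $Y'$ other than $c$, this collar being chosen in $Y'$ so as to contain the marked points. The complement of $X$ is again connected by (G1).
\end{proof}

\subsection{Normal generation by primitive multitwists}

A non-separating Dehn twist normally generates the mapping class group, and J.~Lanier and D.~Margalit have found many other normal generators \cite{LM}. What we need is a lattice of rank $3g-3$ in which \emph{every} primitive vector is one.

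\begin{theo}\label{theo:normal}
Let $g\geqslant3$ and $n\geqslant0$. Every primitive multitwist along $C_G$ normally generates $\Gamma_{g,n}$.
\end{theo}

\begin{proof}
Suppose that the normal closure of a primitive multitwist $\tau_a$ is proper. As $\Gamma_{g,n}$ is finitely generated, it lies in a maximal proper normal subgroup. We obtain a surjection $\rho\colon\Gamma_{g,n}\to Q$ onto a simple group, possibly infinite, with $\rho(\tau_a)=1$. The group $Q$ is non-abelian by (F4), so its nilpotent normal subgroups are trivial.

By Lemmas~\ref{lem:divides} and~\ref{lem:poly}~ii), the exponent $\nu_0$ divides every coordinate of $a$. Hence $\nu_0=1$. By Corollary~\ref{cor:chain}, $\nu_1(x)=1$ for every marked point $x$, and Proposition~\ref{prop:one}~ii) gives $\rho(\Pi_x)=1$. By (F2) and induction, the groups $\Pi_x$ generate the kernel of $\Gamma_{g,n}\to\Gamma_g$. So $\rho$ factors through $\Gamma_g$. The image of $\tau_a$ in $\Gamma_g$ is the multitwist along $C_G$ with the same exponents, and we may thus assume that $n=0$.

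We again have $\nu_0=1$, and Proposition~\ref{prop:one}~i) gives $\rho(\mathcal I_g)=1$. So $\rho$ factors through $\Sp_{2g}(\ZZ)$, which contradicts the following lemma.
\end{proof}

\begin{lem}\label{lem:sp}
Let $n=0$. The image of a primitive multitwist $\tau_a$ along $C_G$ normally generates $\Sp_{2g}(\ZZ)$.
\end{lem}

\begin{proof}
Let $L\subset H_1(S,\ZZ)$ be the Lagrangian summand spanned by the meridians. Choose a symplectic basis $u_1,\dots,u_g,v_1,\dots,v_g$ such that the $u_i$ span $L$. The symplectic automorphisms that fix $L$ pointwise form an abelian group, which is identified with the group of symmetric tensors in $L\otimes L$. The subgroup $\GL(L)\subset\Sp_{2g}(\ZZ)$ acts on it by conjugation in the natural way. Up to sign, $\tau_a$ corresponds to
\[
B=\sum_ea_e\,[c_e]\otimes[c_e]=\sum_{j,l}B_{jl}\,u_j\otimes u_l .
\]

Let $e$ be an edge, and let $b$ and $b'$ be curves on $S$ that run along the boundaries of the two faces containing $e$. By (G2), contracting $B$ with $[b]\otimes[b']$ through the intersection form gives $\pm a_e$. So each $a_e$ is an integral combination of the $B_{jl}$, and the $B_{jl}$ have greatest common divisor $1$.

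Let $N$ be the normal closure of the image of $\tau_a$, and let $M$ be the group of tensors that lie in $N$. It is stable under $\GL(L)$ and contains $B$. We write $w\cdot w'=w\otimes w'+w'\otimes w$. Fix indices $j$ and $l$, possibly equal. As $g\geqslant3$, we can choose $i\notin\{j,l\}$ and then $k\notin\{i,l\}$. Applying $u_j\mapsto u_j+u_i$ to $B$ and subtracting $B$, we get
\[
B'=u_i\cdot\Big(\sum_rB_{jr}u_r\Big)+B_{jj}\,u_i\otimes u_i\in M .
\]
Applying $u_l\mapsto u_l+u_k$ to $B'$ and subtracting $B'$, we get $B_{jl}\,u_i\cdot u_k\in M$. After permuting the basis, we have $B_{jl}\,u_1\cdot u_2\in M$ for all $j$ and $l$. Therefore $u_1\cdot u_2\in M$.

The corresponding element of $N$ sends $v_1$ to $w=v_1\pm u_2$. So the transvections $T_{v_1}$ and $T_w$ agree modulo $N$. The transvection $T_{v_2}$ commutes with $T_{v_1}$ and satisfies the braid relation with $T_w$. Hence $T_{v_2}$ and $T_w$ agree modulo $N$. By conjugation, so do any two transvections whose vectors have intersection number $\pm1$. By (F3) the quotient by $N$ is cyclic, and by (F4) it is trivial.
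\end{proof}

\begin{rem}\mbox{}
\begin{enumerate}
\item The last step of this proof is the classical argument that underlies the criteria of \cite{LM}.
\item The choice of the multicurve matters. If it contains a separating curve or a bounding pair, then one of its primitive multitwists acts trivially on $H_1(S,\ZZ)$.
\end{enumerate}
\end{rem}

\section{Essential dimension, general fibres, the marked case}

We now combine Theorem~\ref{theo:normal} with the reductions of Section~\ref{sec:inertia} to obtain the two main results. We then use the whole pants decomposition $P_G$ to treat covers that depend on the marked points.

\subsection{Covers and fibrations of $\M_{g,n}$}

\begin{theo}\label{theo:ed}
Let $g\geqslant3$ and $n\geqslant0$, and let $\Y\to\M_{g,n}$ be a finite \'etale cover with non-trivial monodromy $\rho$. There is a prime $p$, dividing the order of the image under $\rho$ of a non-separating twist, such that $\ed_p(\Y/\M_{g,n})\geqslant3g-3$.
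\end{theo}

\begin{proof}
The kernel of $\rho$ is a proper normal subgroup. By Theorem~\ref{theo:normal}, it contains no primitive multitwist along $C_G$. This multicurve consists of $3g-3$ non-separating curves, and Proposition~\ref{prop:ed} applies.
\end{proof}

For $n=0$ we have $\ed_p\leqslant\ed\leqslant3g-3$, which proves Theorem~A. The next statement is Theorem~B.

\begin{theo}\label{theo:fib}
Let $g\geqslant3$ and $n\geqslant0$. Let $U\subset\M_{g,n}$ be a dense open subvariety, and let $f\colon U\to Z$ be a dominant morphism with $\dim Z<3g-3$. For $z$ in a dense open subset of $Z$, and for every irreducible component $F$ of $f^{-1}(z)$, the map $\pi_1(F)\to\Gamma_{g,n}$ is surjective.
\end{theo}

\begin{proof}
The normal subgroup $N$ of Proposition~\ref{prop:fib} contains a primitive multitwist along $C_G$. By Theorem~\ref{theo:normal}, $N=\Gamma_{g,n}$.
\end{proof}

\begin{rem}\mbox{}
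\begin{enumerate}
\item For $\M_g[p]\to\M_g$, a non-separating twist has order $p$. Theorem~A thus recovers, for $g\geqslant3$, the result of \cite{FKW} recalled in the introduction.
\item Let $H$ be a non-trivial finite group generated by $g$ elements, for instance a simple group. Let $\Y$ classify the normal subgroups of $\pi_1(S)$ with quotient isomorphic to $H$. One of them contains the meridians $m_i$, and none contains all non-separating simple loops. So the monodromy is non-trivial, and $\ed(\Y/\M_g)=3g-3$.
\item The hypothesis $g\geqslant3$ is necessary, since $\Gamma_2$ has abelianization $\ZZ/10\ZZ$ and a non-trivial cyclic cover has essential dimension $1$. The forgetful map $\M_{g,n}\to\M_g$ shows that the bound $3g-3$ in both theorems is optimal for every $n$.
\item Theorem~\ref{theo:fib} does not extend from fibrations to arbitrary covering families. The images of curves that sweep out a non-trivial connected cover of $\M_g$ give a counterexample.
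\end{enumerate}
\end{rem}

\subsection{Marked curves and Hurwitz spaces}\label{sec:marked}

For $n\geqslant1$ we do not determine the essential dimension of every cover. We show that it is maximal under a mild condition of non-commutativity.

\begin{theo}\label{theo:marked}
Let $g\geqslant3$, and let $\Y\to\M_{g,[n]}$ be a finite \'etale cover with monodromy $\rho$. Suppose that one of the following holds.
\begin{enumerate}
\item $n=1$, and $\rho(\Pi_x)$ is not nilpotent of class at most $2$.
\item $n\geqslant2$, and $\rho(T_\delta)$ does not centralize $\rho(\Gamma_{g,n})$, where $\delta$ bounds a disc with two marked points.
\end{enumerate}
Then $\ed(\Y/\M_{g,[n]})=\ed_p(\Y/\M_{g,[n]})=3g-3+n$ for some prime $p$.
\end{theo}

\begin{proof}
Consider the exponents of the restriction of $\rho$ to $\Gamma_{g,n}$. Since $\rho$ is defined on $\Gamma_{g,[n]}$, the integers $\nu_1(x)$ and $\nu_2(x,y)$ do not depend on the marked points. Let $\nu$ be the first of them in case i), and the second in case ii). By Corollary~\ref{cor:chain}, $\nu$ divides the exponent of every pair. By Proposition~\ref{prop:one}, $\nu\neq1$.

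If $a\in\ZZ^{P_G}$ satisfies $\rho(\tau_a)=1$, then $\nu$ divides every coordinate of $a$, by Lemmas~\ref{lem:divides} and~\ref{lem:poly}~i). So $\ker\rho$ contains no primitive multitwist along $P_G$, and Proposition~\ref{prop:ed} applies.
\end{proof}

Let $m\geqslant3$, and let $n\geqslant2$ be even. The Hurwitz space $\mathcal H_m\to\M_{g,[n]}$ classifies the covers of degree $m$ with monodromy group $\mathfrak S_m$ that are simply branched over the marked points. It corresponds to the action of $\Gamma_{g,[n]}$ on the conjugacy classes of surjections $\theta$, from the fundamental group of the punctured surface onto $\mathfrak S_m$, that send peripheral loops to transpositions.

\begin{cor}
For $g\geqslant3$, we have $\ed(\mathcal H_m/\M_{g,[n]})=3g-3+n$.
\end{cor}

\begin{proof}
Split $S$ along a curve into an unmarked part $S_2$ of genus $2$ and a part $S_1$ of genus $g-2$, and put the base point on this curve. We define $\theta$ by disjoint labelled branch cuts. In $S_1$, take arcs that join the marked points in pairs, labelled $(1\,2)$, and the meridian $b$ of a handle, labelled $(2\,3)$. In $S_2$, take cooriented meridians of the two handles, labelled $(1\,2)$ and $(1\,2\cdots m)$. Then $\theta(\pi_1(S_2))=\mathfrak S_m$.

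Let $\delta$ surround the cut that joins two marked points $x$ and $y$. As $\theta(\delta)=1$, the twist $T_\delta$ fixes the class of $\theta$.

Let $\delta'$ surround an arc in $S_1$ from $x$ to $y$ that crosses $b$ once and crosses no other cut. The two local monodromies in the disc bounded by $\delta'$ are $(1\,2)$ and $(1\,3)$, up to simultaneous conjugation. The twist $T_{\delta'}$ conjugates them by a $3$-cycle on the same letters, so it changes them. It leaves $\theta$ unchanged on $\pi_1(S_2)$. Since $\mathfrak S_m$ has trivial centre, $T_{\delta'}$ moves the class of $\theta$.

Thus $\rho(T_\delta)\neq\rho(T_{\delta'})$, although the two twists are conjugate in $\Gamma_{g,n}$. Condition ii) of Theorem~\ref{theo:marked} is satisfied.
\end{proof}

\begin{thebibliography}{GKM}

\bibitem[ACG]{ACG} E.~Arbarello, M.~Cornalba \& P.~Griffiths, \emph{Geometry of algebraic curves, Vol.~II}, Grundlehren Math. Wiss. 268, Springer, 2011.

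\bibitem[BF]{BF} P.~Brosnan \& N.~Fakhruddin, Fixed points, local monodromy, and incompressibility of congruence covers, \emph{J. Algebraic Geom.} \textbf{33} (2024).

\bibitem[BR]{BR} J.~Buhler \& Z.~Reichstein, On the essential dimension of a finite group, \emph{Compositio Math.} \textbf{106} (1997), 159--179.

\bibitem[CS]{CS} V.~Chernousov \& J.-P.~Serre, Lower bounds for essential dimensions via orthogonal representations, \emph{J. Algebra} \textbf{305} (2006), 1055--1070.

\bibitem[Chi]{Chi} L.~Childers, Simply intersecting pair maps in the mapping class group, \emph{J. Knot Theory Ramifications} \textbf{21} (2012).

\bibitem[DM]{DM} P.~Deligne \& D.~Mumford, The irreducibility of the space of curves of given genus, \emph{Publ. Math. IH\'ES} \textbf{36} (1969), 75--109.

\bibitem[DT]{DT} N.~Dunfield \& W.~Thurston, Finite covers of random $3$-manifolds, \emph{Invent. Math.} \textbf{166} (2006), 457--521.

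\bibitem[EP]{EP} A.~Engler \& A.~Prestel, \emph{Valued fields}, Springer Monographs in Mathematics, Springer, 2005.

\bibitem[FKW]{FKW} B.~Farb, M.~Kisin \& J.~Wolfson, The essential dimension of congruence covers, \emph{Compos. Math.} \textbf{157} (2021), 2407--2432.

\bibitem[FM]{FM} B.~Farb \& D.~Margalit, \emph{A primer on mapping class groups}, Princeton Math. Ser. 49, Princeton University Press, 2012.

\bibitem[GKM]{GKM} A.~Gibney, S.~Keel \& I.~Morrison, Towards the ample cone of $\overline M_{g,n}$, \emph{J. Amer. Math. Soc.} \textbf{15} (2002), 273--294.

\bibitem[Hat]{Hat} A.~Hatcher, On triangulations of surfaces, \emph{Topology Appl.} \textbf{40} (1991), 189--194.

\bibitem[Joh]{Joh} D.~Johnson, The structure of the Torelli group II: a characterization of the group generated by twists on bounding curves, \emph{Topology} \textbf{24} (1985), 113--126.

\bibitem[LM]{LM} J.~Lanier \& D.~Margalit, Normal generators for mapping class groups are abundant, \emph{Comment. Math. Helv.} \textbf{97} (2022), 1--59.

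\bibitem[RY]{RY} Z.~Reichstein \& B.~Youssin, Essential dimensions of algebraic groups and a resolution theorem for $G$-varieties, with an appendix by J.~Koll\'ar and E.~Szab\'o, \emph{Canad. J. Math.} \textbf{52} (2000), 1018--1056.

\bibitem[Ver]{Ver} J.-L.~Verdier, Stratifications de Whitney et th\'eor\`eme de Bertini--Sard, \emph{Invent. Math.} \textbf{36} (1976), 295--312.

\end{thebibliography}

\end{document}
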